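\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\sC{\mathcal{C}}
\newcommand\sD{\mathcal{D}}
\newcommand\sT{\mathcal{T}}
\newcommand\eps{\varepsilon}
\newcommand\ddb{i\partial\bar\partial}
\newcommand\Ric{\operatorname{Ric}}
\newcommand\Real{\operatorname{Re}}
\newcommand\U{\operatorname{U}}

\begin{document}

\title[Scalar-flat K\"ahler resolutions]{Existence of scalar-flat K\"ahler resolutions of quotient singularities and K\"ahler cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every scalar-flat K\"ahler cone with smooth link has a resolution carrying a complete scalar-flat K\"ahler metric asymptotic to the cone. In particular, every isolated quotient singularity $\CC^n/\Gamma$ has a scalar-flat K\"ahler ALE resolution. This answers a question left open by Arezzo and Pacard, which had been settled in dimension two and for special groups. The main step is a gluing theorem along singular strata of any codimension. As Feehan and Leness do in gauge theory, we estimate the deformation of the metric everywhere, but its potential only away from the bubbles.
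\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The method of Arezzo and Pacard \cite{AP} for desingularizing K\"ahler metrics of constant scalar curvature needs a local model at each singular point: a scalar-flat K\"ahler metric on a resolution of the tangent cone. In this article we show that such a model always exists.

\subsection{Statement of results}
Fix a K\"ahler cone $(\sC,\omega_\sC)$ of complex dimension $n\geq3$ over a closed, connected manifold. We write $\omega_\sC=\ddb r^2$, where $r$ is proportional to the distance from the vertex $o$, and denote the Reeb field $J(r\partial_r)$ by $\xi$. The cone is \emph{quasi-regular} if $\xi$ generates a circle action, and \emph{irregular} otherwise. The space $\bar\sC=\sC\cup\{o\}$ is a normal affine variety. A \emph{resolution} is a proper holomorphic map from a connected complex manifold onto $\bar\sC$ which is biholomorphic over $\sC$.

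\begin{thm}\label{thm:main}
Suppose that $\omega_\sC$ is scalar-flat. Then there exist
\begin{itemize}
\item a resolution $X\to\bar\sC$, which is a composition of finitely many weighted blow-ups, and
\item a complete scalar-flat K\"ahler metric $\omega$ on $X$,
\end{itemize}
such that for large $r$,
\begin{equation}\label{eq:AC}
\omega=\ddb(r^2+v),\qquad |\nabla^jv|=O(r^{2-n-j})\quad\text{for all }j\geq0.
\end{equation}
\end{thm}

The theorem applies, for example, to every Calabi--Yau cone, whether or not it has a crepant resolution. For flat cones it gives asymptotically locally Euclidean (ALE) metrics.

\begin{cor}\label{cor:ALE}
Let $\Gamma\subset\U(n)$ be any finite subgroup acting freely on $\CC^n\setminus\{0\}$. Then $\CC^n/\Gamma$ has a resolution with a complete scalar-flat K\"ahler metric which near infinity is
$$
\ddb\bigl(|z|^2+c|z|^{4-2n}+O(|z|^{3-2n})\bigr),\qquad c\in\RR.
$$
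\end{cor}

\subsection{Scalar-flat resolutions and the question of Arezzo and Pacard}
In the introduction to \cite{AP}, Arezzo and Pacard point out that the existence of a scalar-flat K\"ahler ALE resolution is unknown for a general $\Gamma\subset\U(n)$. They therefore make it a hypothesis, assumption (iv), of their desingularization theorem. Corollary \ref{cor:ALE} shows that this hypothesis can always be met.

In dimension two a scalar-flat K\"ahler cone is flat, and the question was settled by Kronheimer \cite{Kr}, LeBrun \cite{Le}, Calderbank and Singer \cite{CS}, and Lock and Viaclovsky \cite{LV}. In higher dimensions we know of three earlier sources of examples.
\begin{itemize}
\item Crepant resolutions carry Ricci-flat metrics, by Joyce \cite{Jo} for quotient singularities and by van Coevering \cite{vC} and Goto \cite{Go} for Calabi--Yau cones. Such resolutions often do not exist.
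\item The Calabi ansatz \cite{Ca}, \cite{HS}, \cite{Si} gives a smooth metric when the Reeb field generates a free circle action. Among flat cones this covers only groups of scalar matrices.
\item Apostolov and Rollin \cite{AR} found scalar-flat orbifold metrics on weighted blow-ups of cyclic quotients. Gluing these at points leads to a smooth resolution if only isolated singularities appear along the way.
\end{itemize}

\subsection{Difficulties in gluing along the singular strata}
We first put a scalar-flat metric on an orbifold obtained by blowing up the vertex. We then remove its singular strata one at a time, by splicing in families of Apostolov--Rollin spaces. The strata need not be points. For the group of order seven acting on $\CC^3$ with weights $(1,2,2)$, the first orbifold is already singular along a curve.

Gluing along a submanifold of a compact manifold was carried out by Seyyedali and Sz\'ekelyhidi \cite{SS}, and extended to certain orbifolds by Najafpour \cite{Na}, in complex codimension $k\geq3$. The restriction has the following source.

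\begin{prob}\label{prob:codim}
The usual uniform estimate bounds a K\"ahler potential by a power $\rho^\delta$ of the distance to the stratum, with $4-2k<\delta<0$. When $k=2$ there is no such $\delta$.
\end{prob}

Feehan and Leness meet a similar difficulty when gluing $\operatorname{PU}(2)$ monopoles \cite[\S\S7, 9.4]{FL}. Their deformation is the image of a potential under an adjoint operator, and the spinor part of that potential has no uniform elliptic estimate near the bubbles. They bound only the deformation there. On the complement of the bubbles they recover the potential, by comparison with the solution of a Dirichlet problem.

We divide the work in the same way. Near the stratum our norm measures only the form $\ddb\phi$. The potential $\phi$ is recovered from Dirichlet problems on holomorphic discs that miss the bubbles. This gives one estimate for all $k\geq2$ (Theorem \ref{thm:linear}). The rescaling argument and the Fourier transform along the stratum are as in \cite{SS}. Rescaling arguments for forms, in place of potentials, also appear in the work of Hein and Tosatti \cite{HT}.

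\begin{prob}\label{prob:irregular}
On an irregular cone the Calabi ansatz does not close up to an orbifold. If $\xi$ is replaced by nearby quasi-regular Reeb fields, the resulting orbifolds are only approximately scalar-flat, and they collapse as the approximation improves.
\end{prob}

If the approximating Reeb flow has period $2\pi/\beta$, we can make the error $O(\beta)$. A Hardy inequality bounds the inverse of the linearized operator uniformly in Sobolev norms, and the collapse costs only a factor $\beta^{-1/2}$ in the Sobolev embedding. A contraction argument therefore still applies.

\subsection{Outline}
Section \ref{sec:prelim} contains the linear theory at infinity and the resolution procedure. The approximate solutions are built and estimated in \S\ref{sec:splice}. We prove vanishing theorems on the limit spaces in \S\ref{sec:vanish}, and deduce the uniform estimate in \S\ref{sec:linear}. Section \ref{sec:first} constructs the first orbifold and deals with Problem \ref{prob:irregular}. The proof is completed in \S\ref{sec:exist}.

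\subsection{Related articles and scope}
For compact varieties, Boucksom, Jonsson and Trusiani \cite{BJT} obtain extremal metrics on resolutions of Fano type by a variational method. For recent work on the scalar curvature of compact blow-ups along submanifolds, see \cite{MY}. Theorem \ref{thm:main} produces one resolution, with exceptional divisors of very different sizes. It makes no assertion about a prescribed resolution or K\"ahler class, or about cones with singular links.

\section{Preliminaries}\label{sec:prelim}

From now on $\omega_\sC$ is scalar-flat. Tensors on an orbifold, and their H\"older norms, are understood in local uniformizing charts. We fix $\alpha\in(0,1)$.

\subsection{The scalar curvature equation}
For $\omega=ig_{j\bar k}dz^j\wedge d\bar z^k$, set $\Delta=g^{j\bar k}\partial_j\partial_{\bar k}$ and $S(\omega)=-\Delta\log\det g$. With $\gamma=\ddb\phi$ we have
\begin{equation}\label{eq:expand}
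S(\omega+\gamma)=S(\omega)-L_\omega\phi+Q_\omega(\phi),\qquad
L_\omega\phi=\Delta^2\phi+\langle\Ric,\gamma\rangle.
\end{equation}
The remainder $Q_\omega$ is a sum of contractions $\Ric*\gamma*\gamma$, $\gamma*\nabla^2\gamma$ and $\nabla\gamma*\nabla\gamma$, whose coefficients are universal smooth functions of $\gamma$. If $\sD=\bar\partial\nabla^{1,0}$, then
\begin{equation}\label{eq:Lich}
\sD^*\sD\phi=L_\omega\phi+g^{j\bar k}\partial_jS\,\partial_{\bar k}\phi.
\end{equation}
On concentric coordinate balls $U'\Subset U$,
\begin{equation}\label{eq:Schauder}
\|\gamma\|_{C^{2,\alpha}(U')}\leq C\bigl(\|L_\omega\phi\|_{C^{0,\alpha}(U)}+\|\gamma\|_{C^0(U)}\bigr),
\end{equation}
where $C$ depends only on the balls and on bounds for the metric. Indeed, $L_\omega\phi$ depends only on $\gamma$. The Poincar\'e lemma and the $L^2$ estimate for $\bar\partial$ give a potential for $\gamma$ with $L^2$ norm at most $C\|\gamma\|_{C^0}$, and we apply the interior Schauder estimate to that potential.

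\subsection{Asymptotically conical orbifolds}

\begin{defn}
A \emph{model} of $\sC$ is a connected K\"ahler orbifold $(Z,\omega)$ with a proper holomorphic map $Z\to\bar\sC$, biholomorphic over $\sC$, such that \eqref{eq:AC} holds for large $r$.
\end{defn}

The singular set of a model is compact. Let $C^{l,\alpha}_\delta(Z)$ be the usual weighted H\"older space of functions of growth $O(r^\delta)$. If $\phi\in C^{4,\alpha}_{2-n}$ and $\omega+\ddb\phi$ is a scalar-flat K\"ahler metric, then it is smooth and is again a model, by elliptic regularity on rescaled annuli.

We use the following facts \cite{LM}, \cite{Ma}. Suppose that $L_{\omega_\sC}$ annihilates no nonzero function $r^\lambda f$, where $\Real\lambda=\delta$ and $f$ is a complex function on the link. Then $L_\omega:C^{4,\alpha}_\delta\to C^{0,\alpha}_{\delta-4}$ is Fredholm, and its kernel is unchanged by small changes of $\delta$. Its cokernel is dual to the kernel of the formal adjoint at the weight $4-2n-\delta$.

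\begin{prop}\label{prop:AC}
On any model, $L_\omega:C^{4,\alpha}_{2-n}\to C^{0,\alpha}_{-2-n}$ is Fredholm of index zero. It is an isomorphism if $\omega$ is scalar-flat.
\end{prop}

\begin{proof}
Suppose that $\phi=r^\lambda f\neq0$ solves $L_{\omega_\sC}\phi=0$ with $\Real\lambda=2-n$. We may assume $\xi f=i\nu f$ with $\nu$ real. Integrate $\bar\phi\,\sD^*\sD\phi$ by parts over $\{1<r<2\}$. The two boundary terms cancel by homogeneity, so $\sD\phi=0$. The $(0,1)$ vector field $W=\frac12(r\partial_r+i\xi)$ obeys $\nabla_WW=W$, so $W^2\phi=W\phi$. This says $\lambda-\nu\in\{0,2\}$. Since $L_{\omega_\sC}$ is real, the same argument applies to $\bar\phi$ and gives $\bar\lambda+\nu\in\{0,2\}$. Hence $\Real\lambda\geq0$, a contradiction, and $L_\omega$ is Fredholm.

By \eqref{eq:Lich}, $L_\omega$ is a compact perturbation of the formally self-adjoint operator $\Real\sD^*\sD$. The weight $2-n$ is its own dual, so the index is zero.

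Now let $S(\omega)=0$ and $L_\omega\phi=0$, with $\phi$ real. Then $\phi\in C^{4,\alpha}_\delta$ for some $\delta<2-n$, so integration by parts gives $\sD\phi=0$. Thus $J\nabla\phi$ is a Killing field tending to zero at infinity. Its inner product with the velocity of a geodesic is constant. Because $r^2$ is strictly convex for large $r$, every geodesic leaving a distant point in an outward direction goes to infinity. The field therefore vanishes at distant points, hence everywhere, and $\phi=0$.
\end{proof}

\subsection{Marked orbifolds and weighted blow-ups}\label{subsec:blowup}
We need a version in families of Fujiki's resolution of cyclic quotient singularities \cite{Fu}. The following structure prevents monodromy of the local groups along a stratum.

\begin{defn}
A complex orbifold is \emph{marked} if
\begin{itemize}
\item no nontrivial element of a local group fixes a hypersurface, and
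\item each local group $G_x$ has a given injective character, which restricts to the given character of $G_{x'}\subset G_x$ for $x'$ near $x$.
\end{itemize}
\end{defn}

Let $Z$ be marked, with compact, nonempty singular set. Let $m$ be the largest order of a local group, and let $\Sigma$ be one of the finitely many components of $\{|G_x|=m\}$. It is a compact complex manifold of codimension $k\geq2$.

Along $\Sigma$ the marking identifies $G_x$ with the group $\mu_m$ of $m$th roots of unity. This group acts on the normal space with constant weights $0<a_1,\dots,a_k<m$, whose greatest common divisor is prime to $m$. After changing the identification by an automorphism of $\mu_m$, we may assume
$$
\gcd(a_1,\dots,a_k)=1.
$$
The marking is then $\lambda\mapsto\lambda^b$ with $b$ prime to $m$. By the Chinese remainder theorem we can choose the integer $b$ prime to every $a_j$ as well.

An \emph{adapted chart} has coordinates $(z,w)\in\CC^k\times\CC^{n-k}$ in which $\lambda\in\mu_m$ multiplies $z_j$ by $\lambda^{a_j}$ and fixes $w$. Put
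$$
B=\{(t,y)\in\CC\times(\CC^k\setminus\{0\})\}/\CC^*,\qquad
\lambda\cdot(t,y_j)=(\lambda^{-m}t,\lambda^{a_j}y_j).
$$
The formula $z_j=t^{a_j/m}y_j$ defines a proper map $B\to\CC^k/\mu_m$, which is an isomorphism of orbifolds off $\{t=0\}$.

A change of adapted charts $(z,w)\mapsto(z',w')$ is $\mu_m$-equivariant. Since $0<a_j<m$, each monomial in $z$ that occurs in $z'_j$ has weight in $a_j+m\ZZ_{\geq0}$. Therefore
\begin{equation}\label{eq:transition}
z_j'=t^{a_j/m}y_j'(t,y,w),
\end{equation}
where $y_j'$ is holomorphic, has weight $a_j$ and vanishes at $y=0$. Likewise $w'$ is holomorphic in $(t,y,w)$ and has weight zero. The maps $(t,y,w)\mapsto(t,y',w')$ patch open subsets of $B\times\CC^{n-k}$ together, and we obtain the \emph{weighted blow-up} $Y\to Z$ along $\Sigma$, with exceptional divisor $E=\{t=0\}$.

\begin{lem}\label{lem:resolve}
The orbifold $Y$ is marked. Repeating the construction finitely many times produces a manifold.
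\end{lem}

\begin{proof}
A local group at a point of $E$ is the stabilizer in $\CC^*$ of some $(0,y)$. It lies in some $\mu_{a_j}$, so its order is less than $m$ and the character $\lambda^b$ is injective on it. On stabilizers of points with $t\neq0$, this character is the old marking. No nontrivial element fixes $E$, because $\gcd(a_j)=1$. So $Y$ is marked. The locus $\{|G_x|=m\}$ has lost one component, and the process terminates by induction.
\end{proof}

\section{Splicing scalar-flat metrics}\label{sec:splice}

In this section $(Z,\omega)$ is a marked scalar-flat model and $Y\to Z$ is the blow-up of \S\ref{subsec:blowup}. We construct K\"ahler metrics $\omega_\eps$ on $Y$ and estimate their scalar curvature. Constants are independent of the small parameter $\eps$.

\subsection{The metric on the fibers}
The following metric is due to Apostolov and Rollin \cite{AR}. We derive it in a form that displays the symmetry and regularity needed for splicing. For each value $a$ taken by the weights, put $N_a=\sum_{a_j=a}|z_j|^2$. Write $N_\bullet=(N_a)$ and $N=\sum N_a$.

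\begin{lem}\label{lem:fiber}
There is a scalar-flat K\"ahler metric $\eta$ on $B$ which equals $\ddb\Psi(N_\bullet)$ off $\{t=0\}$, where:
\begin{enumerate}
\item $\Psi\bigl((T^{a/m}q_a)_a\bigr)-\log T$ is smooth in $(T,q)$ for $T\geq0$, $q_a\geq0$, $q\neq0$;
\item for large $N$, the function $\psi=\Psi-N$ is a constant multiple of $\log N$ plus a smooth function of $(N_\bullet/N,1/N)$.
\end{enumerate}
\end{lem}

\begin{proof}
Set $b_j=m/a_j$ and
$$
P(s)=\prod_{j=1}^k(s+b_j),\qquad G(s)=P(s)-P(0)-P'(0)s+P(0)s,\qquad h=\frac PG-1.
$$
Then $G>0$ for $s>0$, the function $h-1/s$ is smooth at $0$, and $h=O(s^{1-k})$ at infinity. Define
$$
R_j(\sigma)=(\sigma+b_j)\exp\Bigl(-\int_\sigma^\infty\frac{h(s)}{s+b_j}\,ds\Bigr).
$$
We have $R_j'/R_j=(1+h)/(\sigma+b_j)$. So $R_j$ increases from $0$ to $\infty$, and it is $\sigma^{a_j/m}$ times a positive smooth function on $[0,\infty)$. For $z\neq0$ define $\sigma$, $x_j$ and $\Psi$ by
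$$
\sum_j\frac{|z_j|^2}{R_j(\sigma)}=1,\qquad
x_j=\frac{(\sigma+b_j)|z_j|^2}{R_j(\sigma)},\qquad
\Psi=\sum_jx_j+\int_1^\sigma h(s)\,ds.
$$
Clearly $\Psi$ depends only on $N_\bullet$. If $N_a=T^{a/m}q_a$, the implicit function theorem shows that $\sigma/T$ is smooth and positive in $(T,q)$, which gives (1). The functions $R_j/\sigma$ and $\sigma h(\sigma)$ are analytic in $1/\sigma$ near zero, and $R_j/\sigma\to1$. Hence $\sigma/N$ is smooth in $(N_\bullet/N,1/N)$, which gives (2).

Where all $z_j\neq0$, put $u_j=\log|z_j|^2$ and
$$
V_j=\frac{x_j}{\sigma+b_j},\qquad D=\sum_j\frac{V_j}{\sigma+b_j},\qquad D_1=\sum_j\frac{V_j}{(\sigma+b_j)^2}.
$$
The definitions give
$$
\sum V_j=1,\qquad dx_j=x_j\,du_j-hV_j\,d\sigma,\qquad (1+h)D\,d\sigma=\sum V_j\,du_j.
$$
Hence $d\Psi=\sum x_j\,du_j$, and the Hessian of $\Psi$ in the variables $u$ is
$$
H_{ij}=x_i\delta_{ij}-(P-G)\frac{V_iV_j}{PD},\qquad \det H=\frac GP\prod_jx_j,
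$$
with $P$ and $G$ evaluated at $\sigma$. Since $\sum V_j^2/x_j=D$, the Cauchy--Schwarz inequality shows that $H$ is positive definite.

By (1), $\ddb\Psi$ extends to a smooth semipositive form $\eta$ on $B$. In the chart $y_1=1$, its volume density is a constant multiple of $\det H/(|t|^2\prod_{j>1}|y_j|^2)$. This never vanishes, because $G/|t|^2$ and $x_j/|y_j|^2$ are smooth and positive. The other charts are the same, so $\eta$ is K\"ahler.

Finally, take the $x_j$ as coordinates, so that $\partial\sigma/\partial x_j=1/((\sigma+b_j)D)$. The vector field $V=\sum V_j\partial/\partial x_j$ obeys
$$
V\sigma=1,\qquad V(V_j)=0,\qquad VD=-D_1,\qquad \operatorname{div}V=P'/P-D_1/D.
$$
Thus $V/(PD)$ is divergence-free. Abreu's formula \cite{Ab} now gives
$$
S(\eta)=-\sum_{i,j}\frac{\partial^2H_{ij}}{\partial x_i\partial x_j}=\frac{(P-G)''}{PD}=0,
$$
since $P-G$ is affine.
\end{proof}

\subsection{Splicing along the stratum}
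A smooth function on $Z$, such as $|z_j|^2$, need not be smooth on $Y$. Call a function \emph{basic} if it is locally a smooth function of finitely many holomorphic functions on $Z$. Basic functions are smooth on both $Z$ and $Y$.

Cover $\Sigma$ by finitely many adapted charts $(z^\nu,w^\nu)$, with invariant potentials $f_\nu$ for $\omega$. By invariance, the Taylor expansion in $z^\nu$ has the form
$$
f_\nu=f_\nu^0+\sum_aN_a^\nu+e_\nu,\qquad
N_a^\nu=\sum_{a_i=a_j=a}g_{i\bar j}(0,w^\nu)z_i^\nu\bar z_j^\nu,\qquad e_\nu=O(|z^\nu|^3).
$$
Here $f^0_\nu$ collects the terms of bidegrees $(0,0)$, $(2,0)$ and $(0,2)$, and is basic.

Normalizing bump functions of the $w^\nu$ gives a basic partition of unity $\chi_\nu$ near $\Sigma$. On this neighborhood we now write
$$
N_a=\sum_\nu\chi_\nu N_a^\nu,\qquad N=\sum_aN_a,\qquad e=\sum_\nu\chi_\nu e_\nu,\qquad
\Omega=\omega-\ddb(N+e).
$$
The local potentials $\sum_\nu\chi_\nu(f_{\nu'}-f_\nu+f_\nu^0)$ of $\Omega$ are basic, since the differences $f_{\nu'}-f_\nu$ are pluriharmonic.

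For $p\in\Sigma$, a translation and an equivariant linear change turn one of our charts into a \emph{normalized chart}, centered at $p$, in which $\omega(p)$ is the standard form. In it,
\begin{equation}\label{eq:Na}
N_a=\sum_{a_j=a}|z_j|^2+O\bigl(|z|^2(|z|+|w|)\bigr).
\end{equation}
Fix $d_0>0$ so small that all normalized charts contain $\{|z|,|w|\leq4d_0\}$, with $\frac12|z|^2\leq N\leq2|z|^2$ there. Let $\chi$ be a cutoff function equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$. Define
\begin{equation}\label{eq:splice}
\omega_\eps=\Omega+\ddb\Bigl(N+\bigl(1-\chi(N/\eps^2)\bigr)e+\chi(N/d_0^2)\,\eps^2\psi(N_\bullet/\eps^2)\Bigr).
\end{equation}
This equals $\omega$ where $N\geq4d_0^2$, and we extend it by $\omega$.

\subsection{Estimates for the approximate solutions}
Let $\sT=\{N<d_0^2\}\subset Y$. Define a length scale $\rho$ and a weight $\mathsf w$ by
$$
\rho=(\eps^2+N)^{1/2},\quad \mathsf w=\rho^{3/2}\quad\text{on }\sT;\qquad
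\rho=\max(1,r),\quad \mathsf w=\rho^n\quad\text{off }\sT.
$$
For a tensor $\gamma$, let $|\gamma|_{l,\alpha}(x)$ be its $C^{l,\alpha}$ norm for $\omega_\eps$ on a ball about $x$ whose radius is a small fixed multiple of $\rho(x)$. Here the $j$th derivative is weighted by $\rho(x)^j$ and the H\"older seminorm by $\rho(x)^{l+\alpha}$. For functions on $Y$ set
\begin{equation}\label{eq:norms}
\|\phi\|_\eps=\sup_Y\mathsf w\,|\ddb\phi|_{2,\alpha}+\sup_{Y\setminus\sT}\rho^{n-2}|\phi|,\qquad
\|f\|'_\eps=\sup_Y\mathsf w\rho^2|f|_{0,\alpha}.
\end{equation}

\begin{prop}\label{prop:approx}
For small $\eps$, the form $\omega_\eps$ extends across $E$ and makes $Y$ a model. In the normalized charts the following hold with all derivatives, uniformly in $p$.
\begin{enumerate}
\item After dilating the coordinates by $1/\eps$, we have $\eps^{-2}\omega_\eps=\eta+\ddb|w|^2+O(\eps)$ on compact subsets of $B\times\CC^{n-k}$.
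\item Let $d\geq\eps$ be small. After dilating by $1/d$, on compact subsets of $\{z\neq0\}$ the form $d^{-2}\omega_\eps$ differs by $O(d)$ from the scalar-flat metric $\ddb\bigl(|z|^2+|w|^2+(\eps/d)^2\psi\bigr)$, where $\psi$ is evaluated at the point $(d/\eps)z$.
\end{enumerate}
Moreover,
\begin{equation}\label{eq:error}
\|S(\omega_\eps)\|'_\eps\leq C\eps^{5/3}.
\end{equation}
\end{prop}

\begin{proof}
The map $(z,w)\mapsto(\eps z,\eps w)$ lifts to $(t,y,w)\mapsto(t,\eps y,\eps w)$. By \eqref{eq:transition}, and because the $\chi_\nu$ are basic, the pullback of $N_a/\eps^2$ is $|t|^{2a/m}q_a$ with $q_a$ smooth in $(t,y,w,\eps)$. At $\eps=0$ we have $q_a=\sum_{a_j=a}|y_j|^2$. By Lemma \ref{lem:fiber}(1), the pullback of $\ddb\Psi(N_\bullet/\eps^2)$ extends smoothly across $E$ and equals $\eta+O(\eps)$.

Next let $f$ be a holomorphic function on $Z$ near $p$, with $f(p)=0$. The pullback of $f/\eps$ is holomorphic in $(t,y,w,\eps)$. At $\eps=0$ it is a linear function of $w$ alone, by invariance. Since $\Omega$ has basic potentials and agrees with $\omega$ on $T_p\Sigma$, the pullback of $\eps^{-2}\Omega$ is $\ddb|w|^2+O(\eps)$. The term containing $e$ vanishes near $E$ and contributes $O(\eps)$. This proves (1). Assertion (2) follows from \eqref{eq:Na} and Lemma \ref{lem:fiber}(2).

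Lemma \ref{lem:fiber}(2) also gives $|\omega_\eps-\omega|_{l,\alpha}\leq C\eps^2\rho^{-2}$ where $4\eps^2\leq N\leq d_0^2$, and $\omega_\eps-\omega=O(\eps^2|\log\eps|)$ with all derivatives where $N\geq d_0^2$. Together with (1) and (2), this shows that $\omega_\eps$ is positive, with uniformly bounded geometry at scale $\rho$ in uniformizing charts. Comparing with the two scalar-flat metrics, we find
$$
\mathsf w\rho^2|S(\omega_\eps)|_{0,\alpha}\leq C\rho^{3/2}\min(\rho,\eps^2\rho^{-2})+C\eps^2|\log\eps|\leq C\eps^{5/3}
$$
near $\{N\leq4d_0^2\}$. Elsewhere $S(\omega_\eps)=0$.
\end{proof}

\section{Vanishing theorems on the limit spaces}\label{sec:vanish}

By Proposition \ref{prop:approx}, rescaling near $E$ leads either to $(\CC^k\setminus\{0\})\times\CC^{n-k}$ or to $B\times\CC^{n-k}$. We show that neither carries a nonzero solution of the linearized equation with the relevant bounds.

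We first record a removable singularity principle. Let $A$ be a second-order operator with smooth coefficients in an adapted chart. Suppose that $|f|\leq C|z|^{-3/2}$ and that $Af=f'$ off $\{z=0\}$, with $f'$ integrable. Then
\begin{equation}\label{eq:remove}
Af=f'\quad\text{as distributions on the whole chart.}
\end{equation}
Indeed, cutting off a test function at $|z|\sim d$ creates an error $O(d^{2k-7/2})$, which tends to zero because $k\geq2$.

\begin{lem}\label{lem:flat}
Let $\gamma$ be a closed real $(1,1)$-form on $(\CC^k\setminus\{0\})\times\CC^{n-k}$ with harmonic trace and $|\gamma|\leq C|z|^{-3/2}$. Then $\gamma=0$.
\end{lem}

\begin{proof}
A harmonic function bounded by $C|z|^{-3/2}$ extends to $\CC^n$ by \eqref{eq:remove}. Its averages over large balls tend to zero, so it vanishes. Thus $\gamma$ is trace-free. Being closed, it is then also coclosed, so its coefficients are harmonic and vanish for the same reason.
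\end{proof}

\begin{lem}\label{lem:B}
If $L_\eta v=0$ on $B$ and $v=O(|z|^{1/2})$ at infinity, then $v$ is constant.
\end{lem}

\begin{proof}
The end of $B$ is uniformized by the exterior of a ball in $\CC^k$, where $\eta$ is Euclidean up to $O(|z|^{-2})$. The indicial roots of the Euclidean $\Delta^2$ are integers, and none lies in $(4-2k,0)$. The solutions belonging to the root $0$ are the constants, together with $\log|z|$ if $k=2$. The standard asymptotic expansion \cite{LM} therefore gives $v=c+O(|z|^{2-k})$ if $k\geq3$, and $v=c+c'\log|z|+O(|z|^{-1/2})$ if $k=2$, with the corresponding bounds on derivatives. In both cases $|\nabla v|=O(|z|^{1-k})$.

Let $A_R=\{R\leq|z|\leq2R\}$, let $c_R$ be a value of $v$ on $A_R$, and put $\chi_R=\chi(|z|^2/R^2)$. Pairing $\sD^*\sD v=0$ with $\chi_R^4(v-c_R)$ gives
$$
\int_B\chi_R^4|\sD v|^2\leq CR^{-k}\int_{A_R}\chi_R^2|\sD v|\leq C\|\chi_R^2\sD v\|_{L^2(A_R)}.
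$$
This shows first that $\sD v\in L^2$, and then, as $R\to\infty$, that $\sD v=0$. So $\nabla^{1,0}v$ is a holomorphic vector field that decays at infinity. It vanishes by the theorems of Hartogs and Liouville.
\end{proof}

\begin{prop}\label{prop:product}
Let $\gamma$ be a closed real $(1,1)$-form on $B\times\CC^{n-k}$ such that:
\begin{itemize}
\item $|\gamma|\leq C(1+|z|)^{-3/2}$;
\item the local potentials $v$ of $\gamma$ satisfy $Lv=0$ for the product metric;
\item the restriction of $\gamma$ to each slice $B\times\{w\}$ has a global potential of growth $O(|z|^{1/2})$.
\end{itemize}
Then $\gamma=0$.
\end{prop}

\begin{proof}
If $k=n$ this is Lemma \ref{lem:B}, so let $k<n$. The operator $L=L_\eta+2\Delta_B\Delta_w+\Delta_w^2$ commutes with translations in $w$. Each $f=\partial^2v/\partial w_i\partial\bar w_j$ is a coefficient of $\gamma$, so it is a globally defined bounded function with $Lf=0$. We claim that $f$ is independent of $w$.

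With a suitable normalization, the Fourier transform in $w$ turns $L$ into
$$
L_\zeta=\sD^*\sD-2|\zeta|^2\Delta_B+|\zeta|^4.
$$
For $\zeta$ in a compact set not containing $0$, this operator is uniformly coercive on $W^{2,2}(B)$. It remains so after conjugation by a smooth weight equal to $e^{c|z|}$ near infinity, if $c$ is small. Hence, for $g\in C_c^\infty(B)$, the function $L_\zeta^{-1}g$ is smooth in $\zeta$ and decays exponentially on $B$, together with all its derivatives.

Let $\vartheta$ be a Schwartz function of $w$ whose Fourier transform has compact support away from $0$. The inverse transform of $\hat\vartheta(\zeta)L_\zeta^{-1}g$ decreases rapidly, and $L$ maps it to $g\otimes\vartheta$. Thus $\int f\,g\otimes\vartheta=0$. The bounded function $w\mapsto\int_Bf(\cdot,w)g$ therefore has Fourier transform supported at $0$, and so is constant. This proves the claim.

Now $L_\eta f=0$ and $f$ decays, so $f=0$ by Lemma \ref{lem:B}. In particular $\Delta_wv=0$, and so $L_\eta v=0$ on each slice. By the third hypothesis and Lemma \ref{lem:B}, $\gamma$ restricts to zero on every slice. Its remaining components $\partial_B(\partial v/\partial\bar w_j)$ are then holomorphic one-forms on the slices. They decay at infinity, so they vanish by the theorems of Hartogs and Liouville.
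\end{proof}

\section{A global, uniform estimate for the linearized operator}\label{sec:linear}

For fixed $\eps$, the norms \eqref{eq:norms} are equivalent to those of $C^{4,\alpha}_{2-n}(Y)$ and $C^{0,\alpha}_{-2-n}(Y)$, by the maximum principle and Schauder estimates for $\Delta$. The following theorem resolves Problem \ref{prob:codim}.

\begin{thm}\label{thm:linear}
For small $\eps$, the operator $L_{\omega_\eps}:C^{4,\alpha}_{2-n}(Y)\to C^{0,\alpha}_{-2-n}(Y)$ is an isomorphism, and
$$
\|\phi\|_\eps\leq C\|L_{\omega_\eps}\phi\|'_\eps
$$
with $C$ independent of $\eps$.
\end{thm}

\subsection{The Dirichlet problem on discs that miss the bubbles}
Inside $\sT$ the norm $\|\phi\|_\eps$ sees only $\ddb\phi$. The next lemma recovers what we need of the potential.

\begin{lem}\label{lem:disc}
Suppose $\|\phi\|_\eps\leq1$. In each normalized chart, for $2\eps\leq|z|\leq2d_0$ and $|w|\leq d_0$,
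$$
|\phi|\leq C,\qquad |\nabla_z\phi|\leq C|z|^{-1/2}.
$$
\end{lem}

\begin{proof}
Fix such a point $(z_0,w)$. Choose a unitary basis of $\CC^k$ whose members all have inner product of modulus $k^{-1/2}|z_0|$ with $z_0$. Since $k\geq2$, the complex line through $z_0$ in any of these directions has distance $d\geq|z_0|/2\geq\eps$ from the origin. It meets $\{|z|\leq3d_0\}$ in a disc whose boundary lies outside $\sT$.

Let $\zeta$ be a unitary coordinate on the line, centered at the point nearest the origin. On $\{|z|\geq\eps\}$ the metric $\omega_\eps$ is uniformly equivalent to the Euclidean one, so on the disc
$$
|\partial_\zeta\partial_{\bar\zeta}\phi|\leq C(d^2+|\zeta|^2)^{-3/4}.
$$
Let $\phi_0$ be the harmonic function on the disc with the boundary values of $\phi$. It is bounded, and so is its gradient at $z_0$. Green's formula gives
\begin{align*}
|\phi-\phi_0|(\zeta)&\leq C\int\bigl(1+\bigl|\log|\zeta-\zeta'|\bigr|\bigr)|\zeta'|^{-3/2}\leq C,\\
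|\nabla_\zeta(\phi-\phi_0)|(\zeta)&\leq C\int|\zeta-\zeta'|^{-1}(d^2+|\zeta'|^2)^{-3/4}\leq Cd^{-1/2},
\end{align*}
where we integrate over $\zeta'$ in the disc. Using all $k$ directions proves the lemma.
\end{proof}

\subsection{Proof of the uniform estimate}

\begin{proof}[Proof of Theorem \ref{thm:linear}]
The index is zero by Proposition \ref{prop:AC}, so it is enough to prove the estimate. If it fails, there are $\eps_i\to0$ and $\phi_i$ with $\|\phi_i\|_{\eps_i}=1$ and $\|L_{\omega_{\eps_i}}\phi_i\|'_{\eps_i}\to0$. Put $\gamma_i=\ddb\phi_i$. We pass to subsequences freely.

\emph{Step 1: away from the stratum.} By Lemma \ref{lem:disc}, the $\phi_i$ converge in $C^4_{\mathrm{loc}}(Z\setminus\Sigma)$ to a bounded function $\phi$ with $L_\omega\phi=0$. The limit is $O(r^{2-n})$ at infinity, and $|\ddb\phi|\leq C|z|^{-3/2}$ near $\Sigma$. Apply \eqref{eq:remove} to $\phi$ and then to $\Delta\phi$. This shows that $L_\omega\phi=0$ weakly on all of $Z$. So $\phi$ is smooth, and $\phi=0$ by Proposition \ref{prop:AC}.

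Let $\chi_\infty$ be a cutoff function equal to $1$ near infinity and supported where $\omega_{\eps_i}=\omega$. Then $L_\omega(\chi_\infty\phi_i)\to0$ in $C^{0,\alpha}_{-2-n}(Z)$, so $\chi_\infty\phi_i\to0$ in $C^{4,\alpha}_{2-n}(Z)$ by the same proposition. Hence the second term of $\|\phi_i\|_{\eps_i}$ tends to zero, and $\mathsf w|\gamma_i|\to0$ uniformly on $\{\rho\geq d\}$ for each $d>0$.

On the other hand, \eqref{eq:Schauder} at scale $\rho$ shows that $\sup\mathsf w|\gamma_i|$ is bounded away from zero. So there are points $x_i$ with
$$
\rho_i:=\rho(x_i)\to0,\qquad \rho_i^{3/2}|\gamma_i|(x_i)\geq c>0.
$$
Choose normalized charts in which $x_i$ has $w=0$.

\emph{Step 2: on the neck.} Suppose that $\rho_i/\eps_i\to\infty$. The forms $\ddb\bigl(\rho_i^{-1/2}\phi_i(\rho_iz,\rho_iw)\bigr)$ converge in $C^2_{\mathrm{loc}}$ on $\{z\neq0\}$ to a nonzero form bounded by $C|z|^{-3/2}$. By Proposition \ref{prop:approx}(2) the rescaled metrics become Euclidean, so the limit has harmonic trace. This contradicts Lemma \ref{lem:flat}.

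\emph{Step 3: on the bubble.} Suppose that $\rho_i/\eps_i$ is bounded, and put $v_i=\eps_i^{-1/2}\phi_i(\eps_iz,\eps_iw)$. By Proposition \ref{prop:approx}(1), the forms $\ddb v_i$ converge in $C^2_{\mathrm{loc}}(B\times\CC^{n-k})$ to a nonzero form $\gamma$ which satisfies the first two hypotheses of Proposition \ref{prop:product}.

Fix $w$. Lemma \ref{lem:disc} gives $|\nabla_zv_i|\leq C|z|^{-1/2}$ for $2\leq|z|\leq2d_0/\eps_i$. After subtracting constants, we have $|v_i(\cdot,w)|\leq C|z|^{1/2}$ there. Since $\Delta_Bv_i$ is bounded, the maximum principle bounds $v_i(\cdot,w)$ on the compact set $\{|z|\leq2\}\subset B$ as well. A subsequence converges to a potential for $\gamma|_{B\times\{w\}}$ of growth $O(|z|^{1/2})$. Thus the third hypothesis holds too, and $\gamma=0$, a contradiction.
\end{proof}

\section{A scalar-flat metric on a partial resolution}\label{sec:first}

This section supplies the orbifold with which the induction starts. It does not depend on \S\S\ref{sec:splice}--\ref{sec:linear}.

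\begin{thm}\label{thm:first}
The cone $\sC$ has a marked scalar-flat model.
\end{thm}

\subsection{The partial resolution and the Calabi ansatz}
Let $\mathbb T$ be the closure of the Reeb flow, a torus of holomorphic isometries of $\sC$. Give its Lie algebra the lattice of vectors $\zeta$ with $\exp(2\pi\zeta)=1$. We choose a vector $\hat\xi=\beta\zeta$, with $\zeta$ primitive and $\beta>0$.

If $\sC$ is quasi-regular, take $\hat\xi=\xi$. Otherwise, for a large integer $q$, let $q\hat\xi$ be a lattice point nearest to $q\xi$. Then $\beta\geq1/q$, and so
\begin{equation}\label{eq:dioph}
|\hat\xi-\xi|\leq C\beta.
\end{equation}
Moreover $\beta\to0$ as $q\to\infty$, since $\xi$ is not a multiple of a lattice vector. In this case $\beta$ is always taken small, and constants are independent of it.

As in \cite{HeS}, define $\hat r$ by $(-J\hat\xi)\hat r=\hat r$ and $\hat r=1$ on $\{r=1\}$. It is $\mathbb T$-invariant. By \eqref{eq:dioph}, $\hat r=r+O(\beta)$ with all derivatives on compact subsets of $\sC$. By homogeneity, $\ddb\hat r^2$ is a K\"ahler cone metric with Reeb field $\hat\xi$.

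The vector $\zeta$ generates an effective $\CC^*$-action on $\sC$ with finite stabilizers. Put
$$
Z=(\sC\times\CC)/\CC^*,\qquad \lambda\cdot(x,s)=(\lambda x,\lambda^{-1}s).
$$
The map $[x,s]\mapsto s\cdot x$ contracts the compact divisor $\{s=0\}$ to $o$ and exhibits $Z$ as a weighted blow-up of $\bar\sC$. The local groups are subgroups of $\CC^*$. A nontrivial element acts nontrivially both on $s$ and along the divisor. Hence $Z$ is marked.

We use the momentum form of the Calabi ansatz \cite{Ca}, \cite{HS}; for Sasaki manifolds and the limiting case $\beta=0$, compare \cite{Fut}. Define $\Theta$ on $[1,\infty)$ by
\begin{equation}\label{eq:profile}
\tau^{n-1}\Theta(\tau)=\tau^n-1-(n-\beta)(\tau-1).
\end{equation}
Then $\Theta(1)=0$, $\Theta'(1)=\beta$, and $\Theta\geq c(\tau-1)^2/\tau$. Define $F$ on $\RR$ by $F'=\tau$ and $F''=\Theta(\tau)$, normalized so that $F(u)=e^u+O(e^{(2-n)u})$ as $u\to\infty$. Let $\hat\omega=\ddb F(\log\hat r^2)$.

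Let $U\subset\sC$ be a small complex hypersurface transverse to the orbits, and set $\kappa=\log\hat r^2|_U$. The map $U\times\CC\to Z$ is locally a uniformizing chart, and on it $\log\hat r^2=\beta^{-1}\log|s|^2+\kappa$. Since $\Theta'(1)=\beta$, the function $F(u)-u$ is a smooth function of $e^{\beta u}=|s|^2e^{\beta\kappa}$ with positive derivative at $0$. So $\hat\omega$ extends to a K\"ahler metric on $Z$.

With $\theta=\beta^{-1}\arg s$ and $A=\operatorname{Im}\partial\kappa$, this metric is
\begin{equation}\label{eq:calabi}
\tau g_U+\frac{d\tau^2}{2\Theta}+2\Theta\,(d\theta+A)^2,
\end{equation}
where $g_U$ has K\"ahler form $\ddb\kappa$. If $S_U$ is the scalar curvature of $g_U$, then
\begin{equation}\label{eq:calabiS}
S(\hat\omega)=\frac{S_U}\tau-\frac{(\tau^{n-1}\Theta)''}{\tau^{n-1}}=\frac{S_U-n(n-1)}\tau.
\end{equation}
The first equality holds locally for any Reeb field and any profile. The cone itself has profile $\Theta=\tau$, so it is scalar-flat exactly when $S_U=n(n-1)$. This proves Theorem \ref{thm:first} for quasi-regular cones, and in particular for $\CC^n/\Gamma$.

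\subsection{Uniform estimates for irregular cones}
Now let $\sC$ be irregular. By \eqref{eq:calabiS}, the metric $\omega^0=\ddb F(\log r^2)$ on $\sC$ is scalar-flat. Set
$$
\omega=\ddb F\bigl(\chi(r^2)\log\hat r^2+(1-\chi(r^2))\log r^2\bigr).
$$
This is $\hat\omega$ for $r\leq1$ and $\omega^0$ for $r\geq2$, and it is $\omega^0+O(\beta)$ on $\{\frac12\leq r\leq2\}$. So $(Z,\omega)$ is a $\mathbb T$-invariant model. Put $\varrho=\max(1,r)$. Let $H^l$ be the completion of the compactly supported $\mathbb T$-invariant smooth functions in the norm
$$
\|\phi\|_{H^l}^2=\sum_{j\leq l}\int_Z\varrho^{2j-4}|\nabla^j\phi|^2.
$$

\begin{lem}\label{lem:sobolev}
For all $j$ and $l$ we have $|\nabla^j\mathrm{Rm}|\leq C\varrho^{-2-j}$, $|\nabla^jS(\omega)|\leq C\beta$ and $\|\varrho^4S(\omega)\|_{H^l}\leq C\beta$, where in the last norm $\varrho$ is smoothed near $r=1$. Also
\begin{equation}\label{eq:sobolev}
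\sup_Z\varrho^{n-2+j}|\nabla^j\phi|\leq C\beta^{-1/2}\|\phi\|_{H^{j+n+1}}.
\end{equation}
\end{lem}

We keep this smoothing of $\varrho$ below.

\begin{proof}
On $\{r\geq\frac12\}$ the metrics converge smoothly as $\beta\to0$, with uniform conical asymptotics, and the assertions are standard. So consider $\{r\leq1\}$.

Choose finitely many hypersurfaces $U$ and a number $\theta_0>0$, independent of $\beta$, such that the flow boxes $\{|\theta|<\theta_0\}$ embed in $\sC$ and slightly smaller ones cover it. On these, $g_U$ and $A$ are uniformly controlled, and $S_U=n(n-1)+O(\beta)$ with all derivatives.

For $\beta\leq d\leq C$, substitute $\tau=1+dx$ and $\theta=\theta'/d$ in \eqref{eq:calabi}; here $dx$ means the product of $d$ and the new variable $x$. The metric keeps the form \eqref{eq:calabi} in the variables $(x,\theta')$, with $A$ multiplied by $d$ and with profile
$$
d^{-2}\Theta=\tau^{1-n}\bigl((\beta/d)\,x+x^2\,p(\tau-1)\bigr),
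$$
where $p$ is a fixed polynomial with positive coefficients. On $\frac12\leq x\leq2$ these metrics form a smoothly precompact family, and $\theta'$ has period at least $2\pi$. When $d=\beta$ the same is true on the disc $0\leq x\leq2$. So $U\times\CC$ has uniformly bounded geometry over $\{r\leq1\}$, away from $\partial U$. This gives the curvature bounds. The bounds on $S(\omega)$ follow from \eqref{eq:calabiS}, as $S(\omega)$ is supported in $\{r\leq2\}$, a set of bounded volume.

Finally, $\theta$ has period $2\pi/\beta$. So the integral of a nonnegative invariant function over $U\times\CC$ is $\pi/(\beta\theta_0)$ times its integral over the flow box. The Sobolev embedding on balls of fixed radius in $U\times\CC$ now gives \eqref{eq:sobolev}.
\end{proof}

\begin{lem}\label{lem:hardy}
For small $\beta$ and each $l$, the operator $\varrho^4L_\omega:H^{l+4}\to H^l$ has an inverse bounded independently of $\beta$.
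\end{lem}

\begin{proof}
The $(\tau,\theta)$ surfaces in \eqref{eq:calabi} are totally geodesic complex curves. Restricting the Hessian of an invariant function to them gives $|\sD\phi|\geq\Theta|\partial_\tau^2\phi|$. The volume form is $\tau^{n-1}d\tau$ times a volume form on the link.

If $f$ vanishes for large $\tau$, and $\tau_0\geq1$, $j\geq0$, then
$$
\int_{\tau_0}^\infty(\tau-1)^j\tau^{n-3}f^2\,d\tau\leq4\int_{\tau_0}^\infty(\tau-1)^{j+2}\tau^{n-3}(f')^2\,d\tau.
$$
To see this, bound the weight on the left by the derivative of $(\tau-1)^{j+1}\tau^{n-3}$, integrate by parts, and apply the Cauchy--Schwarz inequality. The boundary term at $\tau_0$ has the favorable sign. Taking $j=0$ and $j=2$, and using $\Theta\geq c(\tau-1)^2/\tau$, we obtain
\begin{equation}\label{eq:rellich}
\int_{\{\tau\geq\tau_0\}}\tau^{-2}\phi^2\leq C\int_{\{\tau\geq\tau_0\}}|\sD\phi|^2
\end{equation}
for invariant $\phi$ vanishing near infinity. This holds for both $\hat\omega$ and $\omega^0$.

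Apply \eqref{eq:rellich} for $\omega^0$ on $\{r\geq\frac12\}$, where $\tau$ is comparable to $\varrho^2$. With $\sD$ now defined by $\omega$, we get
$$
\|\varrho^{-2}\phi\|_{L^2(r\geq1/2)}\leq C\|\sD\phi\|_{L^2}+C\beta\|\phi\|_{H^2}.
$$
Next apply \eqref{eq:rellich} for $\hat\omega$ to $\phi$ times a cutoff function that drops from $1$ to $0$ across $K=\{\frac12\leq r\leq1\}$. By interpolation on $K$, for any $\delta>0$,
$$
\|\phi\|_{L^2(r\leq1/2)}\leq C\|\sD\phi\|_{L^2}+\delta\|\phi\|_{H^2}+C_\delta\|\phi\|_{L^2(K)}.
$$
Integration by parts and the curvature bounds give $\|\phi\|_{H^2}\leq C(\|\sD\phi\|_{L^2}+\|\phi\|_{H^0})$. Combine these three inequalities, choosing first $\delta$ and then $\beta$ small. The result is
$$
\|\phi\|_{H^2}\leq C\|\sD\phi\|_{L^2}.
$$

By \eqref{eq:Lich} and Lemma \ref{lem:sobolev}, $\int\phi L_\omega\phi\geq\|\sD\phi\|_{L^2}^2-C\beta\|\phi\|_{H^2}^2$. So $L_\omega$ is uniformly coercive on $H^2$. The Lax--Milgram theorem gives a unique solution of $\varrho^4L_\omega\phi=f$, with $\|\phi\|_{H^2}\leq C\|f\|_{H^0}$. The higher derivatives are bounded by the usual integration by parts, in which the constants depend only on the curvature bounds.
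\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{thm:first}]
Take $l=2n$ and write $\|\cdot\|$ for the $H^{l+4}$ norm. When $Q_\omega(\phi)$ is differentiated at most $l$ times, every factor but one in each product contains at most $n+3$ derivatives of $\phi$. Those factors are bounded pointwise by \eqref{eq:sobolev}. Hence, if $\|\phi_1\|$ and $\|\phi_2\|$ are at most a small multiple of $\beta^{1/2}$,
$$
\|\varrho^4(Q_\omega(\phi_1)-Q_\omega(\phi_2))\|_{H^l}\leq C\beta^{-1/2}(\|\phi_1\|+\|\phi_2\|)\|\phi_1-\phi_2\|.
$$
By Lemmas \ref{lem:sobolev} and \ref{lem:hardy}, the map $\phi\mapsto L_\omega^{-1}(S(\omega)+Q_\omega(\phi))$ preserves a ball of radius $C\beta$ and has Lipschitz constant $O(\beta^{1/2})$ there. For small $\beta$ it has a fixed point $\phi$. By \eqref{eq:sobolev}, $\phi\in C^{4,\alpha}_{2-n}$ and $|\ddb\phi|=O(\beta^{1/2})$. So $\omega+\ddb\phi$ is K\"ahler, and it is scalar-flat by \eqref{eq:expand}.
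\end{proof}

\section{Existence of scalar-flat K\"ahler resolutions}\label{sec:exist}

It remains to solve the nonlinear equation on a weighted blow-up and to carry out the induction.

\subsection{Existence of solutions on the weighted blow-up}

\begin{thm}\label{thm:glue}
Let $(Z,\omega)$ be a marked scalar-flat model that is not a manifold, and let $Y\to Z$ be the blow-up of \S\ref{subsec:blowup}. For all small $\eps$ there is a function $\phi$ with $\|\phi\|_\eps\leq C\eps^{5/3}$ such that $(Y,\omega_\eps+\ddb\phi)$ is a marked scalar-flat model.
\end{thm}

\begin{proof}
Since $\mathsf w\geq\eps^{3/2}$, we have $|\ddb\phi|_{2,\alpha}\leq\eps^{-3/2}\|\phi\|_\eps$. The form of $Q$ and the bounded geometry at scale $\rho$ then give
$$
\|Q_{\omega_\eps}(\phi_1)-Q_{\omega_\eps}(\phi_2)\|'_\eps\leq C\eps^{-3/2}(\|\phi_1\|_\eps+\|\phi_2\|_\eps)\|\phi_1-\phi_2\|_\eps
$$
whenever $\|\phi_1\|_\eps$ and $\|\phi_2\|_\eps$ are at most a small multiple of $\eps^{3/2}$. By \eqref{eq:error} and Theorem \ref{thm:linear}, the map
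$$
\phi\mapsto L_{\omega_\eps}^{-1}\bigl(S(\omega_\eps)+Q_{\omega_\eps}(\phi)\bigr)
$$
preserves a ball of radius $C\eps^{5/3}$ and has Lipschitz constant $O(\eps^{1/6})$ there. Its fixed point obeys $|\ddb\phi|=O(\eps^{1/6})$, so $\omega_\eps+\ddb\phi$ is K\"ahler. It is scalar-flat by \eqref{eq:expand}, and it is a model because $\phi\in C^{4,\alpha}_{2-n}$. The marking is given by Lemma \ref{lem:resolve}.
\end{proof}

\subsection{Completion of the proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Start from the model of Theorem \ref{thm:first}. Apply Theorem \ref{thm:glue} repeatedly, fixing the value of $\eps$ at each step before passing to the next. All centers lie over $o$. By Lemma \ref{lem:resolve}, after finitely many steps we reach a scalar-flat model $(X,\omega)$ that is a manifold. It is complete by \eqref{eq:AC}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ALE}]
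Apply Theorem \ref{thm:main} to the flat cone $(\CC^n\setminus\{0\})/\Gamma$. Expanding the scalar curvature about the Euclidean metric, we see from \eqref{eq:AC} and \eqref{eq:expand} that $\Delta^2v=O(|z|^{-2n-2})$, with the corresponding bounds on derivatives. So outside a ball, $v$ differs by $O(|z|^{5/2-2n})$ from a decaying biharmonic function. The expansion of that function in spherical harmonics begins $c|z|^{4-2n}+O(|z|^{3-2n})$.
\end{proof}

\end{document}
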